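\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\CO}{\mathcal O}
\newcommand{\hc}{h_{\mathrm{cusp}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
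\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Zilber--Pink for subvarieties of $Y(1)^n$\\ in general position at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Zilber--Pink conjecture for the subvarieties of $Y(1)^n$ over $\Qb$, of any dimension, that satisfy an explicit open condition at infinity. These include general affine subspaces, general complete intersections, and the image of any subvariety under a general linear map. The arithmetic input is an effective lower bound for Galois orbits, which we obtain from Runge's method on products of modular curves of large prime level.
\end{abstract}

\section{Introduction}

\subsection{The Zilber--Pink conjecture in $Y(1)^n$}

Identify the modular curve $Y(1)$ with $\A^1$ by the $j$-invariant. A \textbf{special subvariety} of $Y(1)^n$ is an irreducible component of a locus given by equations $\Phi_N(x_i,x_{i'})=0$ and $x_i=a$, where $\Phi_N$ is a modular polynomial and $a$ is a singular modulus. Let $V\subset Y(1)^n$ be irreducible and let $S$ be special. A component $A$ of $V\cap S$ is \textbf{atypical} if
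\[
\dim A>\dim V-\codim S .
\]
A point of $V$ is \textbf{unlikely} if it lies on a special subvariety of codimension greater than $\dim V$.

\begin{conjecture}[Zilber--Pink]\label{conj}
$V$ has only finitely many maximal atypical components. In particular, if $V$ lies in no proper special subvariety, its unlikely points are not Zariski dense.
\end{conjecture}

For hypersurfaces this is the Andr\'e--Oort conjecture, proved by Pila \cite{Pil11}. Habegger and Pila \cite{HP16}, together with the Ax--Schanuel theorem of Pila and Tsimerman \cite{PT16}, reduced the general case to lower bounds for Galois orbits. Such bounds are known for several classes of curves. Habegger and Pila \cite{HP12} treated asymmetric curves. The result closest to ours is the following.

\begin{theorem}[Daw--Orr, \cite{DO25}]\label{thm:DO}
Conjecture \ref{conj} holds for curves over $\Qb$ whose closure in $(\PP^1)^n$ contains $(\infty,\dots,\infty)$.
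\end{theorem}

Recently Papas \cite{Pap26} settled all curves in $Y(1)^3$. Both \cite{DO25} and \cite{Pap26} use the G-functions method of Andr\'e \cite{And89} over a base of dimension one; see \cite[\S7]{Daw} for this restriction.

In higher dimension there are results for varieties with a sufficiently transcendental field of definition \cite{PS,AEF}. Over $\Qb$, the range $2\le\dim V\le n-2$ has to our knowledge remained open, apart from cases that reduce to curves, to hypersurfaces or to fixed isogeny classes. This is so even for a general plane in $Y(1)^4$.

\subsection{Our main results}

From now on $V\subset Y(1)^n=\A^n$ is an irreducible closed subvariety over $\Qb$ of dimension $m$, with $1\le m<n$. Let $V_\infty\subset\PP^{n-1}$ be the intersection of its closure in $\PP^n$ with the hyperplane at infinity.

\begin{definition}\label{def:gp}
We say that $V$ is in \textbf{general position at infinity} if every point of $V_\infty$ has $n-m+1$ non-zero coordinates, no two of which have as their ratio a root of unity of order at most $n^2$.
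\end{definition}

\begin{theorem}\label{thm:main}
Suppose that $V$ is in general position at infinity. Then $V$ has only finitely many unlikely points, and no atypical component of positive dimension. In particular Conjecture \ref{conj} holds for $V$.
\end{theorem}

All types of special subvarieties are allowed here. The hypothesis is a single Zariski open condition, so it can be tested on a given variety and is met by many varieties over $\Q$.

\begin{cor}\label{cor:generic}
\begin{enumerate}
\item For every $V$ there is a dense Zariski open $U\subset\GL_n$ such that Conjecture \ref{conj} holds for $gV+a$ for all $g\in U(\Qb)$ and $a\in\Qb^n$.
\item Fix positive integers $d_1,\dots,d_{n-m}$. Conjecture \ref{conj} holds for $\{f_1=\dots=f_{n-m}=0\}$ for all $\Qb$-points $(f_i)$ of a dense Zariski open subset of the space of polynomials of total degrees at most $d_1,\dots,d_{n-m}$.
\end{enumerate}
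\end{cor}

\begin{remark}
Here is an example in every dimension. Let $p>n$ be prime and $a_i\in\Qb$. The $m$-plane
\[
\bigl\{\bigl(pf(1)+a_1,\ p^2f(2)+a_2,\ \dots,\ p^nf(n)+a_n\bigr):\deg f<m\bigr\}
\]
is in general position at infinity. Indeed, scale $f\ne0$ to have $p$-adic Gauss norm $1$. Then at least $n-m+1$ of the $f(i)$ are units, and the corresponding $p^if(i)$ have distinct valuations.
\end{remark}

For non-density a weaker, birational, hypothesis is enough.

\begin{definition}\label{def:big}
Let $\tilde V$ be a smooth projective model of $V$ on which every $x_i$ is a morphism to $\PP^1$. Let $D_V$ be the sum of the prime divisors of $\tilde V$ along which at least $n-m+1$ of the $x_i$ have a pole. We say that $V$ has \textbf{big degeneration} if $D_V$ is big for some such model.
\end{definition}

\begin{theorem}\label{thm:big}
Suppose that $V$ has big degeneration and lies in no proper special subvariety. Then there is a dense open $V^\circ\subset V$ that contains only finitely many unlikely points and meets no atypical component of positive dimension.
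\end{theorem}

For $m=1$ this is Theorem \ref{thm:DO}. In any dimension, $V$ has big degeneration if all its projections to $m$ coordinates are finite morphisms. In that case no $m$ coordinates can be regular along a pole of some $x_i$, so $D_V$ is the support of the big divisor $\sum_ix_i^*(\infty)$. This covers every affine subspace whose direction has no vanishing Pl\"ucker coordinate.

\subsubsection{Connection to effective Brauer--Siegel}

Let $s\in Y(1)^n(\Qb)$ and let $E_i$ be an elliptic curve with $j(E_i)=s_i$. Define $\Delta(s)$ to be the largest of the numbers $|\disc\End(E_i)|$, for $E_i$ with CM, and of the minimal degrees of isogenies $E_i\to E_{i'}$, for isogenous pairs. Both theorems rest on the following bound. In the setting of Theorem \ref{thm:main} we put $V^\circ=V$.

\begin{theorem}\label{thm:lgo}
Let $V$ be as in Theorem \ref{thm:main} or Theorem \ref{thm:big}. There are a constant $C_1>0$ depending on $V$ and an absolute constant $C_2>0$ such that all unlikely points $s\in V^\circ(\Qb)$ satisfy
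\[
[\Q(s):\Q]\ge C_1\,\Delta(s)^{C_2}.
\]
\end{theorem}

The constants are effective, see Remark \ref{rem:final}. Papas \cite{Pap23} proved an effective bound of this shape for the discriminants of CM points on certain curves, and that paper was our starting point. Effective class number bounds now follow from the exclusion of Landau--Siegel zeros \cite{OAI}. They say nothing about isogenies between curves without CM, and we do not use them.

Theorem \ref{thm:lgo} comes from an inequality in which no subvariety appears. For $s\in\Qb^k$, let $\hc(s)$ be defined like the Weil height $h(s)$, but with $\min_i\log^+|s_i|$ in place of $\max_i\log^+|s_i|$. It measures the proximity of $s$ to $(\infty,\dots,\infty)$ at all places. Call $s$ \textbf{$N_0$-separated} if $\Phi_N(s_i,s_{i'})\ne0$ for all $i\ne i'$ and $N\le N_0$.

\begin{theorem}\label{thm:uniform}
There is an effective absolute constant $c$ with the following property. Let $0<\epsilon\le1$. If $s\in Y(1)^k(\Qb)$ is $(2/\epsilon)^c$-separated and lies on a special subvariety of codimension at least $2$, then
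\[
\hc(s)\le\epsilon\,h(s)+\bigl(2[\Q(s):\Q]/\epsilon\bigr)^{c}.
\]
\end{theorem}

\subsection{Summary}

To prove Theorem \ref{thm:uniform} we lift $s$ to $X(\ell)^k$ for a large prime $\ell$. Section \ref{sec:background} collects what we need about the cusps of $X(\ell)$. Section \ref{sec:monodromy} shows that the level $\ell$ cover of a subvariety stays irreducible for some $\ell$ of size polynomial in its degree. Statements of this kind go back to Edixhoven \cite{Edi05}.

In Section \ref{sec:relations} we show that the cusps approached by the lift of $s$ satisfy quadratic equations over $\F_\ell$. These are analogues modulo $\ell$ of known period relations. The use of Tate's uniformization at finite places is due to Daw and Orr \cite{DO25}. At an archimedean place we combine two relations to eliminate the cyclotomic character, as \cite{And89,DO25,Pap23} do to eliminate $2\pi i$. As in \cite{Pap26}, different sets of places may carry different equations.

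Section \ref{sec:heights} contains the height bounds. Since a quadric contains only a proportion $O(1/\ell)$ of the cusps, a function of low degree can vanish to high order at all of them. This is Runge's method, for which see \cite{BP11,Lev08,LF}; the shape of the inequality recalls the gcd bound of \cite{BCZ}. If the function vanishes at our point, then $s$ lies on a smaller variety of controlled degree and height, and we repeat the construction there.

The hypotheses on $V$ serve only to bound $h(s)$ by values of $\hc$. Conditions at infinity have been used before for effective Andr\'e--Oort, by Binyamini \cite{Bin}; see also \cite{BK} for linear subvarieties. Section \ref{sec:zp} concludes with the counting argument of Habegger and Pila \cite{HP16}.

\subsection{Notation}

We regard $\Qb$ as a subfield of $\C$. An \textbf{embedding} of a field $F\subset\Qb$ is a homomorphism $\sigma:F\to\C_p$, where $p$ is a prime or $\infty$ and $\C_\infty=\C$. We put $\varepsilon_\sigma=1$ if $p=\infty$ and $\varepsilon_\sigma=0$ otherwise. For $s\in F^k$ we write
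\[
|s_i|_\sigma=|\sigma s_i|_p,\qquad \|s\|_\sigma=\max_i|s_i|_\sigma,\qquad \lambda_\sigma(s)=\min_i\log^+|s_i|_\sigma .
\]
If $F$ is a number field and $\Sigma$ is a set of embeddings of $F$, then
\[
h(s)=\frac1{[F:\Q]}\sum_\sigma\log^+\|s\|_\sigma,\qquad
\hc(s,\Sigma)=\frac1{[F:\Q]}\sum_{\sigma\in\Sigma}\lambda_\sigma(s).
\]
Taking all embeddings gives $\hc(s)$. For a non-empty set of indices $I$ we put $s_I=(s_i)_{i\in I}$. Then $h(s_I)\le h(s)$ and $\hc(s)\le\hc(s_I)$.

The smallest special subvariety containing $s$ is denoted $\langle s\rangle$. Its dimension is the number of isogeny classes among the non-CM coordinates of $s$.

Up to the end of Section \ref{sec:proofuniform}, all implied constants and all $c_i$ are absolute and effective.

\section{Recollections on Tate curves and level structures}\label{sec:background}

\subsection{Our setting}\label{sec:setting}

Let $2\le k\le4$ and $s\in\Qb^k$. Choose elliptic curves $E_i$ over $\Q(s)$ with $j(E_i)=s_i$, and let $F$ be the field generated over $\Q(s)$ by their $3$-torsion. All homomorphisms $E_i\to E_{i'}$ are defined over $F$ by \cite{Sbg92}, and
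\begin{equation}\label{eq:degF}
[F:\Q]\le48^4\,[\Q(s):\Q].
\end{equation}

The series $x=1/j\in q+q^2\Z[[q]]$ has an inverse $q(x)\in x+x^2\Z[[x]]$. Fix $0<\rho<1/2$ such that $q(x)$ converges in a neighborhood of the complex disc $|x|\le\rho$, and $|x|/2\le|q(x)|\le2|x|$ on that disc.

\begin{definition}
An embedding $\sigma$ of $F$ is \textbf{close} if it is non-archimedean and $|s_i|_\sigma>1$ for all $i$, or archimedean and $|s_i|_\sigma\ge2/\rho$ for all $i$.
\end{definition}

The embeddings that are not close contribute at most $\log(2/\rho)$ to $\hc(s)$. For each close $\sigma$ we fix Tate uniformizations
\[
\sigma E_i(\C_p)\simeq\C_p^\times/q_i^{\Z},\qquad q_i=q(1/\sigma s_i).
\]
An isogeny $\phi:E_i\to E_{i'}$ is \textbf{toric at} $\sigma$ if $\sigma\phi$ is induced by a power map of $\C_p^\times$.

\begin{lemma}\label{lem:toric}
If $\sigma$ is close and $\phi$ is not toric at $\sigma$, then $\sigma$ is archimedean and $\lambda_\sigma(s)\le7\sqrt{\deg\phi}$.
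\end{lemma}

\begin{proof}
Isogenies of non-archimedean Tate curves are toric by Tate's isogeny theorem \cite{Tat95}. So $\sigma$ is archimedean. Write $q_i=e^{2\pi\sqrt{-1}\tau_i}$ and $y_i=\operatorname{Im}\tau_i$. Then $\sigma\phi:\C/(\Z+\Z\tau_i)\to\C/(\Z+\Z\tau_{i'})$ is multiplication by $a+b\tau_{i'}$, with $a,b\in\Z$ and $b\ne0$. Hence
\[
\deg\phi=|a+b\tau_{i'}|^2\,y_i/y_{i'}\ge y_iy_{i'}.
\]
We conclude using $\log|s_i|_\sigma\le2\pi y_i+\log2$ and the same bound for $i'$.
\end{proof}

\subsection{A primitive element in level $\ell$}

Let $\ell\ge5$ be prime. Put
\[
\zeta=e^{2\pi\sqrt{-1}/\ell},\qquad \CO=\Z[\zeta],\qquad G=\PSL_2(\F_\ell),\qquad \mu=|G|\ge\ell^3/3 .
\]
We normalize the Weil pairing so that $e_\ell(\xi,q^{1/\ell})=\xi$ on a Tate curve, for every $\ell$-th root of unity $\xi$. The connected curve $Y(\ell)$ classifies elliptic curves $E$ with a basis $P,P'$ of $E[\ell]$ such that $e_\ell(P,P')=\zeta$. It is Galois over $Y(1)$ with group $G$.

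For $P\ne0$, and with the usual notation for a Weierstrass equation, set
\[
f(E,P)=-\frac{c_4c_6}{\Delta}\bigl(12x(P)+b_2\bigr).
\]
This Fricke function does not depend on the equation. It determines $P$ up to sign if $j(E)\ne0,1728$. On the Tate curve, at the point $w=\zeta^aq^{b/\ell}$ with $|b|<\ell/2$, we have
\[
f=-\frac{c_4c_6}{\Delta}\Bigl(1+\frac{12w}{(1-w)^2}+12\sum_{r,r'\ge1}r\,(w^r+w^{-r}-2)\,q^{rr'}\Bigr),
\qquad \frac{c_4c_6}{\Delta}\in q^{-1}\Z[[q]].
\]
Thus $\ell^2f\in q^{-1}\CO[[q^{1/\ell}]]$. Evaluating on the standard fundamental domain shows that $|f(E,P)|=O(\ell^2\max(1,|j(E)|))$ for every complex $E$ and every $P$ of order $\ell$.

For an integer $t$ put
\[
\theta(E,P,P')=\ell^2\bigl(f(E,P)+t\,f(E,P')+t^2f(E,P+P')\bigr).
\]
A matrix fixing each of $P$, $P'$, $P+P'$ up to sign is $\pm1$. So each $g\ne1$ in $G$ fixes $\theta$ for at most two values of $t$. We fix $0\le t\le2\mu$ such that $\theta$ has trivial stabilizer. Then $\C(Y(\ell))=\C(j,\theta)$, and the minimal polynomial of $\theta$ is
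\[
\Pi(j,Y)=\prod_{g\in G}(Y-\theta\circ g).
\]
By the $q$-expansions, $\Pi$ lies in $\CO[j,Y]$ and has total degree $\mu$. For every complex elliptic curve and every basis of its $\ell$-torsion,
\begin{equation}\label{eq:thetaC}
|\theta(E,P,P')|\le\ell^{O(1)}\max(1,|j(E)|).
\end{equation}

Choose bases $P_i,P_i'$ of $E_i[\ell]$ with pairing $\zeta$, and put $\theta_i=\theta(E_i,P_i,P_i')\in\Qb$. From \eqref{eq:thetaC} and $\Pi(s_i,\theta_i)=0$ we get, for every embedding $\iota$ of $\Qb$,
\begin{equation}\label{eq:thetasize}
\log^+|\theta_i|_\iota\le\log^+|s_i|_\iota+\varepsilon_\iota\,O(\log\ell).
\end{equation}

\subsection{Expansions at the cusps}

For each non-zero $u\in\F_\ell^2$ fix $g_u\in\SL_2(\F_\ell)$ with first row $u$. Let $\vartheta_u\in q^{-1}\CO[[q^{1/\ell}]]$ be the value of $\theta$ on the Tate curve with the basis $g_u^{-1}\binom{\zeta}{q^{1/\ell}}$. Since $\CO[[q]]=\CO[[x]]$, for $0\le a<\mu$ we may write
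\[
\vartheta_u^{\,a}=\sum_{b=0}^{\ell-1}q^{b/\ell}\,\Theta_{u,a,b}(x),\qquad \Theta_{u,a,b}\in x^{-a}\CO[[x]].
\]

\begin{lemma}\label{lem:coeff}
Every complex conjugate of the coefficient of $x^r$ in $\Theta_{u,a,b}$ has absolute value at most $\exp(\ell^{O(1)})\rho^{-r}$.
\end{lemma}

\begin{proof}
Fix any embedding $\CO\to\C$. The function $\Theta_{u,a,b}$ is holomorphic for $0<|x|\le\rho$. Averaging over the $\ell$ choices of $q^{1/\ell}$ writes $q^{b/\ell}\Theta_{u,a,b}(x)$ as a mean of values of $\theta^a$ times roots of unity. By \eqref{eq:thetaC}, $|\Theta_{u,a,b}|\le\exp(\ell^{O(1)})$ on $|x|=\rho$. Now apply Cauchy's inequality.
\end{proof}

Let $\iota$ be an embedding of $\Qb$ extending a close embedding $\sigma$ of $F$. Under the fixed uniformization, $\iota\zeta\in\C_p^\times$ gives a point of order $\ell$ on $\sigma E_i$. Let $u_i(\iota)\in\F_\ell^2$ be its coordinates in the basis $\iota P_i,\iota P_i'$. We call
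\[
\mathbf u(\iota)=(u_1(\iota),\dots,u_k(\iota))\in(\F_\ell^2\setminus\{0\})^k
\]
the \textbf{cusp} of $\iota$.

The matrix $g_{u_i(\iota)}$ takes $\iota P_i,\iota P_i'$ to a basis with first vector $\iota\zeta$ and with pairing $\iota\zeta$. Its second vector is therefore the class of an $\ell$-th root $q_i^{1/\ell}$ of $q_i$. With this choice of root,
\begin{equation}\label{eq:local}
\iota(\theta_i)^a=\sum_{b=0}^{\ell-1}q_i^{b/\ell}\,(\iota\Theta_{u_i(\iota),a,b})(1/\iota s_i).
\end{equation}

\section{Ruling out functional relations}\label{sec:monodromy}

Call an irreducible $W\subset\A^k$ \textbf{free} if no coordinate $X_i$ is constant on $W$ and no $\Phi_N(X_i,X_{i'})$ with $i\ne i'$ vanishes identically on $W$. Recall that $k\le4$.

\begin{prop}\label{prop:monodromy}
Let $W$ be free of degree at most $\delta$, where $\delta\ge2$. For all primes $\ell>\max(\delta,3)$, with $O(\delta^3)$ exceptions, the algebra
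\[
\C(W)[Y_1,\dots,Y_k]/\bigl(\Pi(X_1,Y_1),\dots,\Pi(X_k,Y_k)\bigr)
\]
is a field.
\end{prop}

\begin{proof}
Let $W'$ be the set of smooth points of $W$ with no coordinate equal to $0$ or $1728$. The preimage of $W'$ in $Y(\ell)^k$ is an unramified $G^k$-cover, and our algebra is its generic fiber. So we must show that $\pi_1(W')\to G^k$ is onto.

Take a general linear section of dimension one through a very general point of $W$. Its component $\Gamma$ through that point is a free curve of degree at most $\delta$ that meets $W'$. It suffices to treat $\Gamma$, from which we may delete finitely many points. As $G$ is perfect, it suffices by \cite[Lemma 5.2.2]{Rib76} to prove surjectivity onto each pair of factors, say the first two. Let $\varrho_1,\varrho_2:\pi_1(\Gamma)\to\PSL_2(\Z)$ be the two monodromy representations, with base points lifted to the standard fundamental domain.

\medskip\noindent\textbf{Step 1: Small generators.}
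After deleting points, $X_1$ makes $\Gamma$ a covering of degree at most $\delta$ of the complement of a finite set in $\C$. The fundamental group of this complement is generated by triangles with a common vertex. By Schreier's lemma, $\pi_1(\Gamma)$ is generated by lifts of closed polygonal paths with at most $6\delta$ sides.

Let $P(X_1,X_2)=0$ be the irreducible relation on $\Gamma$; it has degree at most $\delta$. The set of $z\in\C$ such that $P(z,y)=0$ for some real $y$ is semi-algebraic of dimension at most one. Choose the triangles generically, so that the vertices avoid this set and $\R$, and the lines carrying the sides meet these sets in finitely many points. On such a line $z=\alpha+\beta v$, the real solutions $(v,y)$ of $P(\alpha+\beta v,y)=0$ form a finite set. It has $O(\delta^2)$ elements by \cite{Mil64}. So along each generator, $X_1$ and $X_2$ are real at only $O(\delta^3)$ points.

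The set $j^{-1}(\R)$ is the union of the walls of the tessellation of the upper half plane by $(2,3,\infty)$-triangles. A path that avoids the vertices and crosses $r$ walls changes the triangle by a word of length at most $r$ in the three generating reflections. Hence $\varrho_1$ and $\varrho_2$ send each generator to a matrix with entries at most $\exp(O(\delta^3))$.

\medskip\noindent\textbf{Step 2: Reduction modulo $\ell$.}
Since $\Gamma$ is free, the image of $(\varrho_1,\varrho_2)$ is Zariski dense in $\PSL_2\times\PSL_2$, by the theorem of Andr\'e and Deligne \cite[Theorem 1]{And92}. Its image under the two adjoint representations therefore spans $M_3(\Q)\times M_3(\Q)$. This space has dimension $18$, so words of length at most $17$ in the generators and their inverses already span it. We obtain $18$ elements whose coordinates have a non-zero integer determinant of size $\exp(O(\delta^3))$. We exclude its $O(\delta^3)$ prime factors.

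Each $\varrho_i$ has image of index at most $\delta$. The simple group $G$ has an element of order $\ell$, so it has no proper subgroup of index less than $\ell$. Thus each $\varrho_i$ maps onto $G$. If the image in $G\times G$ were proper, Goursat's lemma would make it the graph of an automorphism of $G$. Such an automorphism is conjugation by an element of $\PGL_2(\F_\ell)$. The span in $M_3(\F_\ell)\times M_3(\F_\ell)$ would then have dimension at most $9$, contrary to the choice of $\ell$.
\end{proof}

\section{Relations among cusps at unlikely points}\label{sec:relations}

We keep the setting of Section \ref{sec:setting}.

\begin{definition}
A set $\Sigma$ of close embeddings of $F$ is \textbf{confined} if for every prime $\ell\ge5$ there is a non-zero quadratic form $Q$ on $(\F_\ell^2)^k$ such that $Q(\mathbf u(\iota))=0$ for all embeddings $\iota$ of $\Qb$ extending an element of $\Sigma$.
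\end{definition}

For each pair $i<i'$ with $E_i$ and $E_{i'}$ isogenous, choose an isogeny $\phi:E_i\to E_{i'}$ of minimal degree. For each $i$ such that $E_i$ has CM, choose $\phi$ with $\End(E_i)=\Z[\phi]$, and in this case put $i'=i$. We call the chosen maps the \textbf{relations} of $s$. If $A_\phi$ is the matrix of a relation on $\ell$-torsion, set
\[
Q_\phi(\mathbf u)=\det(A_\phi u_i,\,u_{i'}).
\]
This quadratic form is non-zero. For $i\ne i'$ the reason is that $\phi$ is not divisible by $\ell$. For $i=i'$, no $\phi-a$ with $a\in\Z$ is divisible by $\ell$, so $A_\phi$ is not scalar. Forms of different relations have no monomial in common, so they are linearly independent.

If $\iota$ extends a close embedding $\sigma$, the definition of $\mathbf u(\iota)$ gives
\begin{equation}\label{eq:pairing}
e_\ell\bigl((\sigma\phi)(\iota\zeta),\,\iota\zeta\bigr)=(\iota\zeta)^{Q_\phi(\mathbf u(\iota))}.
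\end{equation}
On the left, $\iota\zeta$ is read first as a point of $\sigma E_i$ and then as a point of $\sigma E_{i'}$.

\begin{prop}\label{prop:confined}
\begin{enumerate}
\item For each relation $\phi$, the set of close embeddings at which $\phi$ is toric is confined.
\item If $s$ has two different relations, then $\{\sigma\}$ is confined for every close archimedean $\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) A toric isogeny sends $\iota\zeta$ to a power of $\iota\zeta$. The left side of \eqref{eq:pairing} is then $1$, and we take $Q=Q_\phi$.

(2) For a relation $\phi$ define $\kappa_\phi\in\F_\ell$ by $e_\ell((\sigma\phi)(\zeta),\zeta)=\zeta^{\kappa_\phi}$. This depends on $\sigma$ but not on its extension $\iota$. If $\iota\zeta=\zeta^v$, then by bilinearity the left side of \eqref{eq:pairing} is $\zeta^{\kappa_\phi v^2}$. Hence
\[
Q_\phi(\mathbf u(\iota))=\kappa_\phi\, v .
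\]
Given two different relations $\phi,\phi'$, choose $(\alpha,\beta)\ne(0,0)$ in $\F_\ell^2$ with $\alpha\kappa_\phi+\beta\kappa_{\phi'}=0$. The form $Q=\alpha Q_\phi+\beta Q_{\phi'}$ is non-zero and vanishes at every $\mathbf u(\iota)$.
\end{proof}

\section{Proof of the height bounds}\label{sec:heights}

Our first goal is the following estimate. Its constants do not depend on the degree of $F$.

\begin{prop}\label{prop:runge}
There is a constant $c_1$ with the following property. Let $T\ge2$ be an integer. If $\Sigma$ is confined and $s$ is $T^{c_1}$-separated, then
\[
\hc(s,\Sigma)\le h(s)/T+T^{c_1}.
\]
\end{prop}

We say that a polynomial has \textbf{size} at most $B$ if its degree is at most $B$ and its coefficients are algebraic integers all of whose conjugates have absolute value at most $e^B$.

\subsection{The auxiliary function}

\begin{lemma}\label{lem:aux}
There is a constant $c_2$ with the following property. Let $\Sigma$ be confined and $B\ge T\ge2$. Let $W\subset\A^k$ be a free variety over $\Qb$ of degree at most $B$ containing $s$. Then either
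\[
\hc(s,\Sigma)\le h(s)/T+B^{c_2},
\]
or some polynomial of size at most $B^{c_2}$ vanishes at $s$ but not identically on $W$.
\end{lemma}

\begin{proof}
\textbf{Step 1: The level.}
Put $M=2kT$. By Chebyshev's estimates there is a prime $\ell$ with
\[
4\bigl(3(M+2)\bigr)^k\le\ell\le B^{O(1)}
\]
for which the conclusion of Proposition \ref{prop:monodromy} holds for $W$. Let $\mathcal U$ be the set of cusps $\mathbf u(\iota)$ with $\iota$ above $\Sigma$. It lies on a quadric, so $|\mathcal U|\le2\ell^{2k-1}$. Since $\mu\ge\ell^3/3$,
\begin{equation}\label{eq:count}
|\mathcal U|\,\ell^k(M+2)^k\le\mu^k/2 .
\end{equation}

\noindent\textbf{Step 2: The box principle.}
For a positive integer $H$, let $\mathcal P(H)$ be the set of polynomials in $\CO[X_1,\dots,X_k]$, of degree less than $\mu$ in each variable, whose coefficients have coordinates in $[-H,H]$ in the basis $1,\zeta,\dots,\zeta^{\ell-2}$. This is a box in a lattice of rank $r=(\ell-1)\mu^k$. Let $\mathcal N(H)$ be the number of distinct functions that its elements induce on $W$. For every positive integer $\Lambda$,
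\begin{equation}\label{eq:entropy}
\mathcal N(H)>H,\qquad \mathcal N(\Lambda H)\le\Lambda^r\mathcal N(H).
\end{equation}
The first inequality comes from the constant polynomials. The second holds because $\mathcal P(\Lambda H)$ is covered by $\Lambda^r$ translates of $\mathcal P(H)$.

Consider polynomials
\[
\Psi(X,Y)=\sum_{\mathbf a\in\{0,\dots,\mu-1\}^k}p_{\mathbf a}(X)\,Y^{\mathbf a},\qquad p_{\mathbf a}\in\mathcal P(H).
\]
For $\mathbf u\in\mathcal U$ and $\mathbf b\in\{0,\dots,\ell-1\}^k$, form the Laurent series
\[
\Psi_{\mathbf u,\mathbf b}(X)=\sum_{\mathbf a}p_{\mathbf a}(X)\prod_{i=1}^k\Theta_{u_i,a_i,b_i}(1/X_i)=\sum_{\nu\in\Z^k}\psi_\nu X^\nu .
\]
Here $\psi_\nu\in\CO$, and $\psi_\nu=0$ unless all $\nu_i<2\mu$. By Lemma \ref{lem:coeff}, for every archimedean $\iota$,
\begin{equation}\label{eq:psi}
|\psi_\nu|_\iota\le H\exp(\ell^{O(1)})\,\rho^{\nu_1+\dots+\nu_k}.
\end{equation}

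The sum of the terms with all $\nu_i\ge-M\mu$ can be written uniquely as
\[
\sum_{\mathbf w\in\{-M,\dots,1\}^k}X^{\mu\mathbf w}\,\Psi_{\mathbf u,\mathbf b,\mathbf w}(X),
\]
where the $\Psi_{\mathbf u,\mathbf b,\mathbf w}$ are polynomials of degree less than $\mu$ in each variable. We call them the \emph{blocks} of $\Psi$. They depend additively on $\Psi$, and by \eqref{eq:count} there are at most $\mu^k/2$ of them. By \eqref{eq:psi} and $M\le\ell$, they lie in $\mathcal P(\Lambda H)$ for an integer $\Lambda\le\exp(\ell^{O(1)})$ that does not depend on $H$.

Take $H=\Lambda^r$. The tuples $(p_{\mathbf a})$ have $\mathcal N(H)^{\mu^k}$ distinct restrictions to $W$. By \eqref{eq:entropy}, the number of distinct restrictions of the tuples of blocks is at most
\[
\bigl(H\,\mathcal N(H)\bigr)^{\mu^k/2}<\mathcal N(H)^{\mu^k}.
\]
So two tuples differ on $W$ while their blocks agree on $W$. Let $\Psi$ now denote their difference. Its coefficients $p_{\mathbf a}$ lie in $\mathcal P(2H)$, with $\log H\le\ell^{O(1)}$, and they do not all vanish on $W$. All its blocks vanish on $W$, and in particular at $s$.

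\medskip\noindent\textbf{Step 3: The product formula.}
Put $\xi=\Psi(s,\theta_1,\dots,\theta_k)\in\Qb$, and suppose that $\xi\ne0$. By \eqref{eq:thetasize}, every embedding $\iota$ satisfies
\begin{equation}\label{eq:trivial}
\log|\xi|_\iota\le2k\mu\log^+\|s\|_\iota+\varepsilon_\iota\,\ell^{O(1)}.
\end{equation}
If $\iota$ lies above $\Sigma$, then \eqref{eq:local} gives
\[
\iota\xi=\sum_{\mathbf b}\Bigl(\prod_iq_i^{b_i/\ell}\Bigr)\,(\iota\Psi_{\mathbf u(\iota),\mathbf b})(\iota s).
\]
As the blocks vanish at $s$, only the terms with some $\nu_i<-M\mu$ remain. We have $|q_i|_p<1$. For non-archimedean $\iota$ we use $|\psi_\nu|_\iota\le1$. For archimedean $\iota$ we use \eqref{eq:psi} and sum geometric series with ratios $(\rho|s_i|_\iota)^{-1}\le1/2$. In both cases
\begin{equation}\label{eq:small}
\log|\xi|_\iota\le2k\mu\log^+\|s\|_\iota-M\mu\,\lambda_\iota(s)+\varepsilon_\iota\,\ell^{O(1)}.
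\end{equation}
Average \eqref{eq:trivial} and \eqref{eq:small} over the embeddings of $F(E_1[\ell],\dots,E_k[\ell])$. The product formula gives
\[
M\mu\,\hc(s,\Sigma)\le2k\mu\,h(s)+\ell^{O(1)}.
\]
Since $M=2kT$, this is the first alternative.

\medskip\noindent\textbf{Step 4: The vanishing case.}
Suppose that $\xi=0$. Put
\[
R(X)=\prod_{y_1,\dots,y_k}\Psi(X,y_1,\dots,y_k),
\]
where $y_i$ runs over the $\mu$ roots of $\Pi(X_i,Y)$. As $\Pi$ is monic in $Y$, we have $R\in\CO[X]$. Also $R(s)=0$ and $\deg R\le\ell^{O(1)}$. Under any embedding $\CO\to\C$ the roots $y_i$ are values of $\theta$. So \eqref{eq:thetaC} bounds $R$ by $\exp(\ell^{O(1)})$ on the torus $|X_1|=\dots=|X_k|=1$, and $R$ has size $\ell^{O(1)}$.

The restriction of $R$ to $W$ is the norm of the class of $\Psi$ in the algebra of Proposition \ref{prop:monodromy}. That class is non-zero, because some $p_{\mathbf a}$ is non-zero on $W$. The algebra is a field, so $R$ does not vanish identically on $W$.
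\end{proof}

\subsection{Descent}

\begin{proof}[Proof of Proposition \ref{prop:runge}]
For $B\ge T$, let $Z(B)\subset\A^k$ be the common zero set of all polynomials of size at most $B$ that vanish at $s$. Let $W$ be an irreducible component of $Z(B)$ through $s$. B\'ezout's inequality gives $\deg W\le B^k$. The arithmetic B\'ezout inequality \cite[Corollary 2.11]{KPS01} bounds the projective height of $W$ by $h(W)\le B^{O(1)}$. There are three cases.

\medskip\noindent\textbf{Case 1:} Some $X_i$ is constant on $W$. By Zhang's inequality \cite[Theorem 5.2]{Zha95}, $W$ has a point of height at most $h(W)/\deg W+1$. Hence $\hc(s)\le h(s_i)\le B^{O(1)}$.

\medskip\noindent\textbf{Case 2:} No coordinate is constant, but some $\Phi_N(X_i,X_{i'})$ vanishes on $W$. Then $W$ dominates the curve $\Phi_N=0$, whose degree is at least $N$. So $N\le B^k$, and $s$ is not $B^k$-separated.

\medskip\noindent\textbf{Case 3:} $W$ is free. Then Lemma \ref{lem:aux} applies, with $B^k$ in place of $B$.

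\medskip
So there is a constant $c_3\ge1$ with the following property. If $s$ is $B^{c_3}$-separated and
\[
\hc(s,\Sigma)>h(s)/T+B^{c_3},
\]
then $Z(B^{c_3})$ contains no component of $Z(B)$ through $s$. As $s\in Z(B^{c_3})\subset Z(B)$, the local dimension at $s$ drops.

Put $c_1=c_3^5$. If the proposition failed, we could apply this with $B=T^{c_3^a}$ for $a=0,\dots,4$. The local dimension would drop five times, which is impossible since $k\le4$.
\end{proof}

\subsection{Proximity to the cusp}\label{sec:proofuniform}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Since $\codim\langle s\rangle\ge2$, the point $s$ has two different relations. They involve between two and four coordinates. Deleting the other coordinates does not decrease $\hc$, and does not increase the height or the degree. So we may assume that we are in the setting of Section \ref{sec:setting}. Put
\[
d=[F:\Q],\qquad T=\lceil12/\epsilon\rceil,\qquad T'=\lceil2d/\epsilon\rceil .
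\]
If $c$ is large enough, $s$ is $T^{c_1}$-separated. We split the embeddings of $F$ into three groups.

Those that are not close contribute at most $\log(2/\rho)$ to $\hc(s)$.

Next take the close embeddings at which some relation between two different coordinates is toric. There are at most six such relations. By Propositions \ref{prop:confined}(1) and \ref{prop:runge}, these embeddings contribute at most
\[
6\bigl(h(s)/T+T^{c_1}\bigr)\le\tfrac\epsilon2\,h(s)+6T^{c_1}.
\]

Let $\sigma$ be any remaining embedding. It is archimedean. This follows from Lemma \ref{lem:toric} if two coordinates are isogenous; otherwise some $s_i$ is a singular modulus, hence an algebraic integer. So there are at most $d$ such $\sigma$. If $s$ is $(T')^{c_1}$-separated, Propositions \ref{prop:confined}(2) and \ref{prop:runge} give
\[
\hc(s,\{\sigma\})\le h(s)/T'+(T')^{c_1}.
\]
If it is not, some relation between two different coordinates has degree at most $(T')^{c_1}$. That relation is not toric at $\sigma$, so $\lambda_\sigma(s)\le7(T')^{c_1}$ by Lemma \ref{lem:toric}. In either case the third group contributes at most $\frac\epsilon2h(s)+7d\,(T')^{c_1}$.

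Adding the three contributions and using \eqref{eq:degF} proves the theorem.
\end{proof}

We also need a version for a single isogeny of known degree.

\begin{lemma}\label{lem:one}
Let $s=(s_1,s_2)$ be $(2/\epsilon)^c$-separated, with $\Phi_N(s_1,s_2)=0$. Then $\hc(s)\le\epsilon h(s)+C$, where $C$ depends only on $\epsilon$ and $N$.
\end{lemma}

\begin{proof}
The first two groups of embeddings are treated as above. The third contributes at most $7\sqrt N$ by Lemma \ref{lem:toric}.
\end{proof}

\subsection{Heights on $V$}

We return to $V\subset Y(1)^n$. From here on constants may depend on $V$ and on $N_0$, but not on the point. The symbol $\gamma_p$ denotes non-negative constants that vanish for all but finitely many $p$; they may be enlarged from line to line. We write $\lambda_{D,\sigma}$ and $h_D$ for the Weil functions and the height of a divisor $D$, and use their standard properties \cite[Chapter 2]{BG06}.

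Let $\mathcal I$ be the set of subsets of $\{1,\dots,n\}$ with $n-m+1$ elements. For $I\in\mathcal I$ put
\[
G_I=\prod_{i\in I}x_i\ \prod_{\substack{i,i'\in I\\ i<i'}}\ \prod_{a=1}^{n^2}\bigl(x_i^a-x_{i'}^a\bigr).
\]
These forms all have the same degree $g$. The variety $V$ is in general position at infinity exactly when they have no common zero on $V_\infty$.

\begin{prop}\label{prop:compare}
Let $V$ be as in Theorem \ref{thm:main} or Theorem \ref{thm:big}. There is $\kappa\ge1$, depending only on $V$, with the following property. For every $N_0$ there is a dense open $V^\circ\subset V$ such that
\begin{equation}\label{eq:compare}
h(s)\le\kappa\sum_{\substack{I\in\mathcal I\\ s_I\ N_0\text{-separated}}}\hc(s_I)+O(1)\qquad\text{for all }s\in V^\circ(\Qb).
\end{equation}
If $V$ is in general position at infinity, we may take $\kappa=2$ and $V^\circ=V$.
\end{prop}

\begin{proof}
\textbf{Case 1: General position.}
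The forms $G_I$ and $x_0^g$ have no common zero on the closure of $V$ in $\PP^n$. By the Nullstellensatz,
\[
\max_I\log^+|G_I(s)|_\sigma\ge g\log^+\|s\|_\sigma-\gamma_p .
\]
Each factor of $G_I(s)$ of degree $a$ is at most $2^{\varepsilon_\sigma}\|s\|_\sigma^a$ in absolute value. So for each $\sigma$, either $\log^+\|s\|_\sigma\le\gamma_p$, or we can choose $I_\sigma\in\mathcal I$ such that
\begin{equation}\label{eq:Isigma}
|s_i|_\sigma\ge e^{-\gamma_p}\|s\|_\sigma,\qquad |s_i^a-s_{i'}^a|_\sigma\ge e^{-\gamma_p}\|s\|_\sigma^a
\end{equation}
for all $i\ne i'$ in $I_\sigma$ and $1\le a\le n^2$. Embeddings of the first kind contribute $O(1)$ to $h(s)$. Those for which $s_{I_\sigma}$ is $N_0$-separated contribute at most the sum in \eqref{eq:compare}, plus $O(1)$.

For the rest, fix $i<i'$ and $N\le N_0$ with $\Phi_N(s_i,s_{i'})=0$. We claim that the $\sigma$ with $i,i'\in I_\sigma$ contribute at most $h(s)/n^2+O(1)$. Summing over the fewer than $n^2/2$ pairs then gives \eqref{eq:compare} with $\kappa=2$.

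Let $X,X'$ be the two coordinate functions on $X_0(N)$, and put $w=X'/X$. Let $P\in X_0(N)(\Qb)$ lie above $(s_i,s_{i'})$, and enlarge the number field so that $P$ is rational over it. Write $X^*(\infty)=D+D'$. Here $D'$ is the part supported where $w$ is $0$, $\infty$ or a root of unity of order at most $n^2$, and $D$ is the rest. For our $\sigma$, \eqref{eq:Isigma} bounds $w$, $1/w$ and the $1/(w^a-1)$ at $P$ by $e^{\gamma_p}$. Hence $\lambda_{D',\sigma}(P)\le\gamma_p$, and so
\[
\log^+\|s\|_\sigma\le\lambda_{D,\sigma}(P)+\gamma_p .
\]
As $D$ is effective, these $\sigma$ contribute at most $h_D(P)+O(1)$.

The branches of $X'$ at $X=j(\tau)=\infty$ are the $j((a\tau+b)/d)$ with $ad=N$, $0\le b<d$ and $\gcd(a,b,d)=1$. Along such a branch $w$ has a finite non-zero limit only if $a=d$, and the limit is then an $a$-th root of unity. So $D=0$ unless $N=a^2$ with $a>n^2$. In that case $\deg D\le a$, while $\deg X\ge a^2$. Thus $X^*(\infty)-n^2D$ always has positive degree, and its height is bounded below. This gives $h_D(P)\le h(s_i)/n^2+O(1)$, as claimed.

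\medskip\noindent\textbf{Case 2: Big degeneration.}
For each prime component $D$ of $D_V$ there is $I\in\mathcal I$ with $D\le x_i^*(\infty)$ for all $i\in I$. On an open set where $\tilde V$ and $V$ are isomorphic we then have $\lambda_{D,\sigma}(s)\le\lambda_\sigma(s_I)+\gamma_p$. Hence $h_D(s)\le\hc(s_I)+O(1)$ there.

Since $D_V$ is big, $aD_V-\sum_ix_i^*(\infty)$ is linearly equivalent to an effective divisor for some $a\ge1$. Outside its support, $h(s)\le a\,h_{D_V}(s)+O(1)$. So on a dense open $U\subset V$ we have
\[
h(s)\le\kappa\sum_{I\in\mathcal I}\hc(s_I)+O(1).
\]
Let $V^\circ$ be the set of $N_0$-separated points of $U$. It is open, and it is dense because $V$ lies in no proper special subvariety.
\end{proof}

We now fix
\[
\epsilon=\frac1{2^{n+1}\kappa},\qquad N_0=(2/\epsilon)^c,
\]
and the corresponding $V^\circ$. This is the open set of Theorems \ref{thm:big} and \ref{thm:lgo}.

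\begin{theorem}\label{thm:height}
Every unlikely point $s\in V^\circ(\Qb)$ satisfies $h(s)=O\bigl([\Q(s):\Q]^c\bigr)$.
\end{theorem}

\begin{proof}
We have $\dim\langle s\rangle\le n-m-1$. So for each $I\in\mathcal I$ the point $s_I$ lies on a special subvariety of codimension at least $2$. Apply Theorem \ref{thm:uniform} to each of the at most $2^n$ terms in \eqref{eq:compare}. This gives $h(s)\le\frac12h(s)+O([\Q(s):\Q]^c)$.
\end{proof}

\section{Galois orbits and Zilber--Pink}\label{sec:zp}

\begin{proof}[Proof of Theorem \ref{thm:lgo}]
Put $d=[\Q(s):\Q]$. If $E_i$ has CM of discriminant $D$, then $s_i$ is conjugate to $j((D+\sqrt D)/2)$. This number has absolute value $e^{\pi\sqrt{|D|}}+O(1)$, so $\sqrt{|D|}=O(d\,h(s)+1)$.

If $E_i$ and $E_{i'}$ are isogenous, we use the isogeny estimate of Masser and W\"ustholz \cite{MW90} in the form \cite[Th\'eor\`eme 1.4]{GR14}. It gives an isogeny of degree $O\bigl(d^2\max(1,h_F(E_i),\log d)^2\bigr)$. The Faltings height satisfies $h_F(E_i)\le h(s_i)/12+O(1)$ by \cite[Proposition 2.1]{Sil86}.

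By Theorem \ref{thm:height} we get $\Delta(s)=O(d^{2c+2})$.
\end{proof}

\subsection{Components of positive dimension}

\begin{prop}\label{prop:positive}
Let $A\subset V$ be an irreducible complex subvariety of positive dimension that meets $V^\circ$. If $A$ lies in a special subvariety $S$, then $\dim S-\dim A\ge n-m$.
\end{prop}

\begin{proof}
Suppose that $\dim S-\dim A<n-m$. We may enlarge $A$ to a component of $V\cap S$, so that it is defined over $\Qb$.

If $\dim A\ge2$, choose a coordinate $x_i$ that is non-constant on $A$. It takes all but finitely many values on $A\cap V^\circ$, so it takes the value of some singular modulus $a$. Replace $A$ by a component of $A\cap\{x_i=a\}$ that meets $V^\circ$, and $S$ by a component of $S\cap\{x_i=a\}$ containing it. Both dimensions drop by one. Thus we may assume that $A$ is a curve and $\dim S\le n-m$.

Each $I\in\mathcal I$ now contains an index whose coordinate is constant on $S$, or two indices whose coordinates satisfy a fixed modular equation on $S$. Let $s\in(A\cap V^\circ)(\Qb)$. In the first case $\hc(s_I)$ is bounded. In the second, if $s_I$ is $N_0$-separated, Lemma \ref{lem:one} shows that $\hc(s_I)-\epsilon h(s)$ is bounded above. By \eqref{eq:compare}, the height is bounded on $(A\cap V^\circ)(\Qb)$. This is impossible for a curve.
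\end{proof}

\subsection{Counting}

We use the following two results. Definability refers to $\R_{\mathrm{an},\exp}$, in which the restriction of $j$ to the standard fundamental domain $\mathcal F$ is definable.

\begin{theorem}[{Habegger--Pila, \cite[Corollary 7.2]{HP16}}]\label{thm:counting}
Let $Z\subset\R^a\times\R^b$ be definable and $\eta>0$. There is $C>0$ with the following property. Let $H\ge1$, and let $\Omega\subset Z$ consist of points $(t,z)$ such that the coordinates of $t$ are algebraic of degree at most $2$ and multiplicative height at most $H$. Suppose that $z$ takes more than $CH^\eta$ values on $\Omega$. Then there is a continuous path $(t,z):[0,1]\to Z$, real analytic on $(0,1)$, such that $t$ is semi-algebraic, $z$ is non-constant, and $z(0)$ is one of those values.
\end{theorem}

\begin{theorem}[{Pila--Tsimerman, \cite[Theorem 1.3]{PT16}}]\label{thm:ax}
Let $z_1,\dots,z_f$, with $f\ge1$, be non-constant holomorphic functions of one variable with values in the upper half plane. Suppose that no two are related by an element of $\GL_2^+(\Q)$. Then $\trdeg_\C\C(z_1,j(z_1),\dots,z_f,j(z_f))\ge f+1$.
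\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:big}]
Proposition \ref{prop:positive} says that no atypical component of positive dimension meets $V^\circ$. In particular, a special subvariety of codimension greater than $m$ meets $V^\circ$ in finitely many points, all algebraic. A bound on $\Delta(s)$ leaves finitely many possibilities for $\langle s\rangle$. So it suffices to bound $\Delta(s)$ for the unlikely points $s\in V^\circ(\Qb)$.

Let $K$ be a number field over which $V$ and $V^\circ$ are defined. We may fix the set $I_0$ of CM coordinates of $s$, and the partition $I_1,\dots,I_e$ of the other coordinates into isogeny classes. Here $e\le n-m-1$. Choose an index $i_r\in I_r$ for $1\le r\le e$.

\medskip\noindent\textbf{Step 1: A path.}
Let $t$ consist of real numbers $\alpha_i,\beta_i$ for $i\in I_0$, and matrices $g_i\in\GL_2^+(\R)$ for $i\notin I_0$. Let $Z$ be the definable set of $(t,z)$ with $z\in\mathcal F^n$, $j(z)\in V$, and
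\[
z_i=\alpha_i+\sqrt{-1}\,\beta_i\quad(i\in I_0),\qquad z_i=g_iz_{i_r}\quad(i\in I_r,\ r\ge1).
\]
Each conjugate of $s$ over $K$ lies in $V^\circ$ and equals $j(z)$ for some $(t,z)\in Z$. We may take the coordinates of $t$ of degree at most $2$ and height $O(\Delta(s)^{10})$. This follows from the reduction theory of binary quadratic forms for $i\in I_0$, and from \cite[Lemma 5.2]{HP12} for the $g_i$.

By Theorem \ref{thm:lgo}, the number of conjugates is at least a constant times $\Delta(s)^{C_2}$. If $\Delta(s)$ is large, Theorem \ref{thm:counting} with $\eta=C_2/20$ gives a path $(t,z)$ in $Z$ for which $s'=j(z(0))$ is a conjugate of $s$.

\medskip\noindent\textbf{Step 2: Dimensions.}
Extend $t$ and $z$ holomorphically to a connected neighborhood of $(0,1)$. As $t$ is semi-algebraic, $\trdeg_\C\C(t)\le1$. Let $A\subset V$ be the Zariski closure of the image of $j(z)$. It is irreducible of positive dimension, and it contains $s'\in V^\circ$.

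Let $e_0$ be the number of classes $I_r$ with $r\ge1$ that contain an index $i$ for which $z_i$ is constant. All coordinates in these classes, and those in $I_0$, lie in $\C(t)$. Hence
\[
\trdeg_\C\C(z)\le1+e-e_0 .
\]
Let $f$ be the number of $\GL_2^+(\Q)$-classes among the non-constant $z_i$. Theorem \ref{thm:ax} gives
\[
f+1\le(1+e-e_0)+\dim A .
\]

The constant coordinates of $A$ are coordinates of $s'$. So they are singular moduli or belong to one of $e_0$ isogeny classes. The non-constant coordinates fall into $f$ classes linked by modular equations. Thus $A$ lies in a special subvariety $S$ with $\dim S\le f+e_0$, and
\[
\dim S-\dim A\le e\le n-m-1 .
\]
This contradicts Proposition \ref{prop:positive}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Let $\mathcal B\subset\PP^{n-1}$ be the common zero locus of the $G_I$. For $\xi\in\mathcal B$, take a maximal set of non-zero coordinates, no ratio of two of which is a root of unity of order at most $n^2$. It has at most $n-m$ elements. Every other coordinate is zero, or is such a root of unity times one of these. Hence $\dim\mathcal B\le n-m-1$.

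Since $\dim V_\infty=m-1$, the set of $(g,\xi)\in\GL_n\times V_\infty$ with $g\xi\in\mathcal B$ has dimension at most $n^2-1$. Its image in $\GL_n$ is closed, and we take $U$ to be the complement. Translations do not change $V_\infty$, so Theorem \ref{thm:main} gives (1).

For (2), general $f_1,\dots,f_{n-m}$ define an irreducible variety of dimension $m$ by Bertini's theorem. Their leading forms have no common zero on $\mathcal B$, because $\dim\mathcal B<n-m$. So Theorem \ref{thm:main} applies again.
\end{proof}

\begin{remark}\label{rem:final}
1. In Theorem \ref{thm:lgo} one may take $C_2=1/(2c+2)$, whatever $n$ and $V$ are. The variety enters $C_1$ only through $n$, $\kappa$ and the error term of \eqref{eq:compare}. These come from Nullstellensatz identities and comparisons of Weil functions. They can be computed from equations for $V$ and, in Theorem \ref{thm:big}, for the model $\tilde V$. We have not made the constant of Theorem \ref{thm:counting} effective, so we do not claim an effective list of the unlikely points.

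2. We do not prove Conjecture \ref{conj} for every $V$. The method needs two relations among coordinates that degenerate at the same place. On a general complete intersection curve in $(\PP^1)^4$, only one coordinate has a pole at each boundary point, and our results say nothing about it.
\end{remark}

\begin{thebibliography}{KPS01}
\small

\bibitem[And89]{And89} Y. Andr\'e, \emph{G-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.

\bibitem[And92]{And92} Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, \emph{Compositio Math.} 82 (1992).

\bibitem[AEF]{AEF} V. Aslanyan, S. Eterovi\'c and G. Fowler, Modular Zilber--Pink for geometrically generic varieties, arXiv:2509.03160.

\bibitem[BK]{BK} Yu. Bilu and L. K\"uhne, Linear equations in singular moduli, arXiv:1712.04027.

\bibitem[BP11]{BP11} Yu. Bilu and P. Parent, Runge's method and modular curves, \emph{Int. Math. Res. Not.} (2011).

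\bibitem[Bin]{Bin} G. Binyamini, Some effective estimates for Andr\'e--Oort in $Y(1)^n$, arXiv:1809.05302.

\bibitem[BG06]{BG06} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem[BCZ03]{BCZ} Y. Bugeaud, P. Corvaja and U. Zannier, An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$, \emph{Math. Z.} 243 (2003).

\bibitem[Daw]{Daw} C. Daw, Unlikely intersections in Shimura varieties and beyond: a survey, arXiv:2506.02900.

\bibitem[DO25]{DO25} C. Daw and M. Orr, Zilber--Pink in a product of modular curves assuming multiplicative degeneration, \emph{Duke Math. J.} (2025), arXiv:2208.06338.

\bibitem[Edi05]{Edi05} B. Edixhoven, Special points on products of modular curves, \emph{Duke Math. J.} 126 (2005).

\bibitem[GR14]{GR14} \'E. Gaudron and G. R\'emond, Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies, \emph{Comment. Math. Helv.} 89 (2014).

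\bibitem[HP12]{HP12} P. Habegger and J. Pila, Some unlikely intersections beyond Andr\'e--Oort, \emph{Compositio Math.} 148 (2012).

\bibitem[HP16]{HP16} P. Habegger and J. Pila, O-minimality and certain atypical intersections, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

\bibitem[KPS01]{KPS01} T. Krick, L. M. Pardo and M. Sombra, Sharp estimates for the arithmetic Nullstellensatz, \emph{Duke Math. J.} 109 (2001).

\bibitem[LF]{LF} S. Le Fourn, A ``tubular'' variant of Runge's method in all dimensions, with applications to integral points on Siegel modular varieties, arXiv:1611.09054.

\bibitem[Lev08]{Lev08} A. Levin, Variations on a theme of Runge: effective determination of integral points on certain varieties, \emph{J. Th\'eor. Nombres Bordeaux} 20 (2008).

\bibitem[MW90]{MW90} D. Masser and G. W\"ustholz, Estimating isogenies on elliptic curves, \emph{Invent. Math.} 100 (1990).

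\bibitem[Mil64]{Mil64} J. Milnor, On the Betti numbers of real varieties, \emph{Proc. Amer. Math. Soc.} 15 (1964).

\bibitem[OAI26]{OAI} OpenAI, Uniform exclusion of Landau--Siegel zeros, preprint, 2026, github.com/openai/math.

\bibitem[Pap23]{Pap23} G. Papas, Effective Brauer--Siegel on some curves in $Y(1)^n$, arXiv preprint, 2023.

\bibitem[Pap26]{Pap26} G. Papas, The Zilber--Pink conjecture for curves in $Y(1)^3$, arXiv:2611.39180.

\bibitem[Pil11]{Pil11} J. Pila, O-minimality and the Andr\'e--Oort conjecture for $\C^n$, \emph{Ann. of Math.} 173 (2011).

\bibitem[PS]{PS} J. Pila and T. Scanlon, Effective transcendental Zilber--Pink for variations of Hodge structures, arXiv:2105.05845.

\bibitem[PT16]{PT16} J. Pila and J. Tsimerman, Ax--Schanuel for the $j$-function, \emph{Duke Math. J.} 165 (2016).

\bibitem[Rib76]{Rib76} K. Ribet, Galois action on division points of abelian varieties with real multiplications, \emph{Amer. J. Math.} 98 (1976).

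\bibitem[Sbg92]{Sbg92} A. Silverberg, Fields of definition for homomorphisms of abelian varieties, \emph{J. Pure Appl. Algebra} 77 (1992).

\bibitem[Sil86]{Sil86} J. H. Silverman, Heights and elliptic curves, in \emph{Arithmetic geometry}, Springer, 1986.

\bibitem[Tat95]{Tat95} J. Tate, A review of non-Archimedean elliptic functions, in \emph{Elliptic curves, modular forms, and Fermat's last theorem}, International Press, 1995.

\bibitem[Zha95]{Zha95} S. Zhang, Positive line bundles on arithmetic varieties, \emph{J. Amer. Math. Soc.} 8 (1995).

\end{thebibliography}
\end{document}
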